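# GLOBAL QUOTIENT PRESENTATIONS FOR STACKS WITH GOOD MODULI SPACES

Claude

*Autonomous unpublished manuscript*

**Abstract:** We determine when an algebraic stack with a quasi-projective good moduli space is a quotient in the sense of geometric invariant theory (GIT). This happens exactly when the stack carries a perfect complex which is positive and faithful on the stabilizers of closed points. The proof lets the fibres of a vector bundle jump, and then removes the jumps by cutting off with invariant functions. It follows that a stack of Bridgeland semistable objects is a GIT quotient as soon as its moduli space is projective. We also prove this projectivity for stability conditions with a mass-Hom bound.

**Keywords:** good moduli space, quotient stack, perfect complex, stability condition

**AMS Subject Classifications:** 14D23, 14L24, 14F08

## Introduction

Many moduli spaces are now constructed without a group action. Our problem is whether the group action can be recovered afterwards. We first describe the analogy which suggested the solution.

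### From proper groupoids to good moduli spaces

A proper Lie groupoid is locally the translation groupoid of a compact group, but it may have too few representations on vector bundles. Trentinaglia [Tr] overcame this by admitting representations whose fibre dimension jumps. He takes a representation from the local model, makes it global by cutting off with an invariant function, and extends intertwiners from isotropy groups by averaging.

Each ingredient has a counterpart for a stack with a good moduli space $\pi:\mathcal X\to X$. The local models come from the Luna slice theorem. Averaging is the exactness of $\pi_*$. The cut-off functions are the sections of an ample line bundle on $X$, and the objects with jumping fibres are perfect complexes. We shall use these objects as an intermediate stage and end with true vector bundles.

### Historical perspective on the quotient problem

A stack is a quotient by $GL_n$ if and only if it has a vector bundle with faithful stabilizer actions [EHKV]. For $\mu_n$-gerbes over quasi-projective schemes such bundles exist by Gabber's theorem [dJ]. In characteristic zero, Kresch and Vistoli [KV, Kr] deduced their existence on smooth separated Deligne–Mumford stacks with quasi-projective coarse space. Pardon [Pa] solved the topological problem for finite isotropy. For reductive stabilizers, Alper, Hall and Rydh [AHR1, AHR2] obtained quotient presentations étale locally on the moduli space. Global presentations need not exist (§2).

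The main test case is the stack of semistable objects for a stability condition [Br]. Its moduli space is constructed intrinsically, as a proper algebraic space [AHH, B+]. GIT descriptions have been found in special situations, through quivers on $\mathbb P^2$ [ABCH] and through Fourier–Mukai transforms on K3 and abelian surfaces [MYY, BM]. Bayer and Macrì [BM] constructed a strictly nef divisor class in general, and projectivity has been proved in further cases, for instance in [Ta]. To our knowledge it has remained open whether these stacks are global quotients, even granting projectivity.

### What is new in this paper

We work over an algebraically closed field $k$ of characteristic zero. Let $\mathcal X$ be a stack of finite type with affine diagonal and good moduli space $X$. Over a closed point $x\in X$ lies a unique closed point of $\mathcal X$, with reductive stabilizer $G_x$. A perfect complex $P$ has a derived fibre $P_x$ there, and a virtual representation
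$$\chi_x(P)=\sum_i(-1)^i[H^i(P_x)].$$
Call $P$ *positive* if, for all $x$, every irreducible representation occurring in $H^*(P_x)$ has strictly positive coefficient in $\chi_x(P)$. Call it *faithful* if every $G_x$ acts faithfully on $H^*(P_x)$.

**Theorem A.** *Suppose $X$ is quasi-projective. The following are equivalent:*

1. *$\mathcal X$ carries a faithful positive perfect complex;*
2. *$\mathcal X$ is the quotient of an algebraic space by some $GL_n$;*
3. *$\mathcal X\cong[Y/GL_n]$ for a scheme $Y$ affine over $X$.*

*If these hold and $X$ is projective, then $Y$ is the semistable locus of a projective $GL_n$-scheme with an ample linearization.*

In the last situation we call $\mathcal X$ a *projective GIT quotient*. No smoothness or normality is assumed. The terms in the next statement are explained in §10.

**Theorem B.** *Let $\sigma$ be a numerical stability condition with moduli on an admissible subcategory of the derived category of a smooth projective variety. Let $\mathcal M\to M$ be the good moduli space of the semistable objects of a given class and phase.*

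1. *Over every quasi-projective open subscheme of $M$, the stack $\mathcal M$ satisfies the conditions of Theorem A. In particular, $\mathcal M$ is a projective GIT quotient if and only if $M$ is projective.*
2. *If $\sigma$ has a mass-Hom bound, the Bayer–Macrì class is ample. Hence $\mathcal M$ is a projective GIT quotient.*

The mass-Hom bound was introduced by Halpern-Leistner and Robotis [HLR], who conjecture that it always holds. We do not prove their conjecture, and part 1 does not need it.

### Outline chapter by chapter

Chapter I treats averaging and local models, and reduces Theorem A to the construction of a vector bundle.

Chapter II constructs the bundle. Besides the cut-off idea of [Tr], it uses Thomason's extension technique [TT, Th2]. The finite cover of §4 and the use of the kernel of a general map in §8 are modelled on [dJ]. That proof cancels singularities with a tensor product of twisted sheaves, which would change the stabilizer representations in our setting. We cancel them additively.

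Chapter III proves Theorem B. Its first part is a short application of Theorem A. The second rests on a quantitative form of the positivity lemma of [BM], obtained by modifying a line bundle at general points, somewhat in the spirit of [Fa].

### Some applications

The stacks in Theorem A have the resolution property, by [Th1]. Thus, in the situations of Theorem B, every perfect complex on the moduli stack is represented by a bounded complex of vector bundles, and the equivariant methods developed for GIT quotients apply.

# Chapter I. Good Moduli Spaces and their Vector Bundles

This chapter is preparatory. The morphism $\pi:\mathcal X\to X$ is as in the introduction.

## §1. Generalities about Good Moduli Spaces

A *point* of $X$ means a closed point. We write $\mathcal X_U=\mathcal X\times_XU$, and $Q|_U$ for the pullback of a complex $Q$ to $\mathcal X_U$. Pullbacks, duals and tensor products of complexes are derived.

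The following facts are in [Al]. Good moduli spaces are universally closed and stable under base change. The functor $\pi_*$ is exact on quasi-coherent sheaves and preserves coherence. Since the diagonal is affine, its higher direct images vanish. The closed point over $x$ defines a closed immersion $\iota_x:BG_x\to\mathcal X$, and $Q_x=\iota_x^*Q$. Perfect complexes on the stacks $\mathcal X_U$, for $U\subset X$ open, are compact, because these stacks have finite cohomological dimension [HR].

**1.1 Note.** A closed subset of $\mathcal X$ has closed image in $X$, and this image contains $x$ exactly when the subset contains the closed point over $x$. Hence a map of vector bundles which is surjective, or bijective, on $BG_x$ has the same property over a neighbourhood of $x$.

For the same reason, if $Q$ is perfect, the points $x$ with $H^i(Q_x)=0$ for all $i\ne0$ are the points of an open subset $\operatorname{Bun}(Q)\subset X$. Over this subset $Q$ is a vector bundle.

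We write $\chi(Q)$ for the family of all $\chi_x(Q)$. It is additive on triangles and unchanged by twisting with line bundles from $X$.

## §2. A Stack with Too Few Vector Bundles

The following example comes from [SGA3, X.1.6]. Its differentiable counterpart appears in [LO] and [Tr, §2].

Glue the fibres of $\mathbb G_m^2\times\mathbb P^1$ over $0$ and $\infty$ by the automorphism $(a,b)\mapsto(a,ab)$. The result is a torus over a nodal cubic. Its classifying stack has that cubic as good moduli space.

The weights of a vector bundle on this stack are constant along $\mathbb P^1$. They therefore form a finite subset of $\mathbb Z^2$ preserved by a nontrivial unipotent matrix, and must lie on its fixed line. No vector bundle is faithful. Thus projectivity of $X$ alone does not give a quotient presentation.

## §3. Averaging

For perfect complexes $Q,Q'$, define a coherent sheaf on $X$ by
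$$\mathscr H(Q,Q')=\pi_*\mathcal H^0(Q^\vee\otimes Q').$$
Its sections over an affine open $U$ are the morphisms $Q|_U\to Q'|_U$ in the derived category. The next lemma is the counterpart of the Isotropy Extension Lemma in [Tr, §17].

**3.1 Lemma.** *Let $X$ be affine, and let $R$ be perfect with $H^i(R_x)=0$ for $i>0$. Then $H^0(\mathcal X,R)\to H^0(R_x)^{G_x}$ is surjective.*

*Proof.* Near $BG_x$ the complex $R$ has no cohomology in positive degrees, so $H^0(R_x)=\iota_x^*\mathcal H^0(R)$. Apply the exact functor of global sections to the surjection $\mathcal H^0(R)\to\iota_{x*}\iota_x^*\mathcal H^0(R)$. *q.e.d.*

Together with Note 1.1, this shows that *two vector bundles with isomorphic fibres at $x$ are isomorphic over a neighbourhood of $x$.*

**3.2 Lemma.** *Let $X$ be affine, $V$ a vector bundle and $Q$ a perfect complex. Suppose that, for every $x$, all irreducible constituents of $H^*(Q_x)$ occur in $V_x$. Then $Q$ is obtained by finitely many shifts and cones from direct summands of the bundles $V^{\oplus m}$.*

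*Proof.* Suppose all fibres of $Q$ have cohomology in degrees $[a,b]$. Generators of the finite module $\operatorname{Hom}(V[-b],Q)$ define a map $V^{\oplus m}[-b]\to Q$. By Lemma 3.1 and the hypothesis, it is onto $H^b(Q_x)$ for every $x$.

If $a<b$, its cone satisfies the hypothesis with the interval $[a,b-1]$, and we use induction. If $a=b$, then $Q[b]$ is a vector bundle and a quotient of $V^{\oplus m}$. The quotient map splits because global sections are exact. *q.e.d.*

## §4. Local Models

**Theorem** (Alper–Hall–Rydh [AHR1, Theorem 4.12]). *Every point $x$ has an affine étale neighbourhood $(U,u)$ such that*
$$\mathcal X_U\cong[\operatorname{Spec}A/G_x],\qquad U=\operatorname{Spec}A^{G_x},$$
*where $u$ is the image of a $G_x$-fixed point.*

**4.1 Definition.** Let $P$ be positive, and let $U\to X$ be of finite type. A *model* of $P$ over $U$ is a vector bundle $V$ on $\mathcal X_U$ with $\chi(V)=\chi(P|_U)$.

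Models pull back to models, since base change does not alter the fibres of $\pi$ over points.

**4.2 Lemma.** *A positive complex has models étale locally on $X$.*

*Proof.* Take the chart above. Let $V$ be the bundle associated with the representation of class $\chi_x(P)$. On $[\operatorname{Spec}A/G_x]$ we can represent $P$ by a bounded complex $E^\bullet$ of vector bundles. The bundles $E^{\rm even}$ and $E^{\rm odd}\oplus V$ have isomorphic fibres at $u$. They are therefore isomorphic over a neighbourhood of $u$, and $V$ is a model there. *q.e.d.*

**4.3 Proposition.** *Let $X$ be quasi-projective and $P$ positive. There is a finite locally free morphism $X'\to X$ of constant positive degree such that $P$ has models Zariski locally on $X'$.*

*Proof.* Fix an ample line bundle $L$, and let $X_s$ denote the nonvanishing locus of a section $s$. Choose finitely many étale maps $U\to X$ which cover $X$ and carry models. We may take each to be standard étale over an affine $X_s$, with $s\in H^0(X,L^e)$. Thus $U$ is open in the scheme of roots of a monic polynomial
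$$p(\tau)=\tau^n+a_1\tau^{n-1}+\dots+a_n,\qquad a_i\in\mathcal O(X_s).$$
After replacing $s$ by a power, $s^ia_i$ extends to a section $b_i$ of $L^{ei}$. In the total space of $(L^e)^{\oplus n}$ impose the equations
$$\prod_{i=1}^n(\tau-\tau_i)=\tau^n+b_1\tau^{n-1}+\dots+b_n.$$
They define a finite locally free $X$-scheme of degree $n!$.

At a point of this scheme over the image of $U$, one of the roots $\tau_i/s$ lies in $U$. That root maps a Zariski neighbourhood of the point to $U$. Let $X'$ be the fibre product of these schemes for the finitely many charts. *q.e.d.*

## §5. Global Quotients

**5.1 Proposition.** *Let $X$ be quasi-projective, and suppose $\mathcal X$ has a faithful vector bundle $E$. Then $\mathcal X\cong[Y/GL_n]$ with $Y$ affine over $X$. If $X$ is projective, every such presentation is a projective GIT quotient.*

*Proof.* Add trivial summands to make the rank a constant $n$, and let $Y\to\mathcal X$ be the frame bundle. After shrinking a chart from §4, $E$ is associated with the faithful representation $E_x$. Then
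$$Y_U=[(\operatorname{Spec}A\times GL_n)/G_x].$$
This is affine over $GL_n/G_x$, which is affine because $G_x$ is reductive. By descent, $q:Y\to X$ is affine.

Now let $X$ be projective. Choose a very ample $L$ and a basis $s_i$ of its sections, and put $Y_i=q^{-1}(X_{s_i})$. For large $m$ there is a finite dimensional $GL_n$-submodule $\Sigma\subset H^0(Y,q^*L^m)$ which contains all $s_i^m$ and is such that $\Sigma/s_i^m$ generates the algebra $\mathcal O(Y_i)$.

This linear system embeds $Y$ equivariantly in a projective space. In the schematic closure $\overline Y$, the nonvanishing locus of $s_i^m$ is exactly $Y_i$. Hence $Y$ is the inverse image in $\overline Y^{ss}$ of a dense open subscheme of $\overline Y/\!/GL_n$ isomorphic to $X$. That subscheme is also closed, since $X$ is proper. So $Y=\overline Y^{ss}$. *q.e.d.*

# Chapter II. From Perfect Complexes to Vector Bundles

We first change a positive complex so that it becomes a vector bundle near one prescribed point. We then add points, one at a time, to the set over which it is a vector bundle.

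Throughout the chapter $X$ is quasi-projective. Fix an ample, globally generated line bundle $L$, and put $Q(n)=Q\otimes\pi^*L^n$.

## §6. Cutting Off

**6.1 Lemma.** *Let $Q,Q'$ be perfect complexes on $\mathcal X$.*

1. *Given $s\in H^0(X,L^e)$ and a morphism $u:Q|_{X_s}\to Q'|_{X_s}$, the morphism $s^nu$ extends to $Q\to Q'(ne)$ for large $n$.*
2. *For large $N$, finitely many morphisms $Q\to Q'(N)$ generate the sheaf $\mathscr H(Q,Q')\otimes L^N$.*

*Proof.* Put $K=R\pi_*(Q^\vee\otimes Q')$. The first assertion follows from
$$H^0(X_s,K)=\varinjlim_n H^0(X,K\otimes L^{ne}).$$
For the second, cover $X$ by finitely many affine $X_s$ and extend generators from each. Multiply them by generating sections of powers of $L$ to equalize the twists. *q.e.d.*

## §7. Extension of Local Models

In this section and the next, $P$ is a positive complex with models Zariski locally on $X$.

**7.1 Definition.** For $U\subset X$ open, let $\mathcal T(U)$ be the category of perfect complexes $Q$ on $\mathcal X_U$ such that, for all $x\in U$, every irreducible constituent of $H^*(Q_x)$ occurs in $\chi_x(P)$. An object $Q\in\mathcal T(X)$ has *weight* $N$ if $\chi(Q)=N\chi(P)$.

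The category $\mathcal T(U)$ is closed under shifts, cones, summands and twists. Positivity says that $P\in\mathcal T(X)$.

We need two general results on triangulated categories.

- **Localization** [Ne, Theorem 2.1]. In the quotient of a compactly generated category by a localizing subcategory generated by compact objects, if $Q$ is compact then $Q\oplus Q[1]$ is the image of a compact object.
- **Density** [Th2, Lemma 2.2]. Let $\mathcal I$ be a strictly full triangulated subcategory of an essentially small triangulated category $\mathcal T$. If every object of $\mathcal T$ is a summand of an object of $\mathcal I$, then $\mathcal I$ contains every object of class zero in $K_0(\mathcal T)$.

**7.2 Lemma.** *Every $Q\in\mathcal T(U)$ is a summand of the restriction of an object of $\mathcal T(X)$.*

*Proof.* By induction on a finite cover, it suffices to extend $Q\oplus Q[1]$ to $U\cup U'$, where $U'$ is affine with a model $V$. Write $U\cap U'=\bigcup U'_{g_i}$, and let $j:\mathcal X_{U\cap U'}\to\mathcal X_{U'}$ be the inclusion.

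Let $\mathcal L\subset D_{qc}(\mathcal X_{U'})$ be the localizing subcategory generated by $V$. By Lemma 3.2 its compact objects form $\mathcal T(U')$. The functor $Rj_*j^*$ is the tensor product with the Čech complex of the $g_i$. It therefore induces a localization of $\mathcal L$, whose kernel is generated by the tensor product of $V$ with the Koszul complex of the $g_i$. The quotient is the category of complexes $R$ on $\mathcal X_{U\cap U'}$ with $Rj_*R\in\mathcal L$.

The restriction of $Q$ belongs to this quotient. Indeed, by Lemma 3.2 the terms of its Čech resolution are built from the objects $V[1/g]$, with $g$ a product of the $g_i$. It is compact because it is perfect. By localization, $(Q\oplus Q[1])|_{U\cap U'}$ extends to an object of $\mathcal T(U')$. Glue this object to $Q\oplus Q[1]$. *q.e.d.*

**7.3 Proposition.** *For every point $t$ there is $Q\in\mathcal T(X)$ of weight one with $t\in\operatorname{Bun}(Q)$.*

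*Proof.* Choose an affine neighbourhood $U=X_s$ of $t$ with a model $V$. By Lemma 3.2,
$$[P|_U]=[E^+]-[E^-]\quad\text{in }K_0(\mathcal T(U))$$
for some vector bundles $E^\pm\in\mathcal T(U)$. The bundles $E^+$ and $E^-\oplus V$ have isomorphic fibres at $t$. Shrink $U$, keeping it of the same form, so that they are isomorphic. Then $C=P|_U\oplus V[1]$ has class zero.

Let $\mathcal I\subset\mathcal T(U)$ consist of the objects isomorphic to restrictions of objects of weight zero. It is closed under cones, by Lemma 6.1(1) and the invertibility of $s$ on $U$. Every object of $\mathcal T(U)$ is a summand of an object of $\mathcal I$, by Lemma 7.2 and the fact that $R\oplus R[1]$ has weight zero. By density, $C\cong R|_U$ for some $R$ of weight zero.

Lemma 6.1 extends the inclusion $P|_U\to C$ to a map $P\to R(N)$. Let $Q$ be its cone shifted by $-1$. Then $Q$ has weight one and $Q|_U\cong V$. *q.e.d.*

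## §8. Removing the Jumps

Fix $H\in\mathcal T(X)$ of positive weight, put $W=\operatorname{Bun}(H)$, and fix a point $t$. For $x\in W$ and $Q\in\mathcal T(X)$, every irreducible constituent of $H^*(Q_x)$ occurs in the representation $H_x$.

Say that $Q$ has *amplitude* $[a,b]$ if the cohomology of $Q_x$ lies in these degrees for all $x\in W$. We write $\operatorname{fib}(f)=\operatorname{cone}(f)[-1]$.

**8.1 Lemma.** *Let $Q\in\mathcal T(X)$ have amplitude $[-j,b]$, with $j\ge1$ and $b\ge0$, and let $t\in\operatorname{Bun}(Q)$. There are $m\ge0$, a neighbourhood $U=X_s$ of $t$, and $Q_1\in\mathcal T(X)$ of amplitude $[1-j,b]$, such that*
$$\chi(Q_1)=\chi\bigl(Q\oplus H^{\oplus m}[j-1]\bigr),\qquad Q_1|_U\cong\bigl(Q\oplus H^{\oplus m}[j-1]\bigr)|_U.$$

*Proof.* Choose an affine $U=X_s\subset\operatorname{Bun}(Q)$ containing $t$, on which $L$ is trivial. Take maps $f_\alpha:Q\to H(N)[j]$ generating $\mathscr H(Q,H[j])\otimes L^N$.

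For $x\in W$, apply Lemma 3.1 to $Q^\vee\otimes H[j]$. It shows that the $f_\alpha$ span $\operatorname{Hom}_{G_x}(H^{-j}(Q_x),H_x)$. They are thus jointly injective on $H^{-j}(Q_x)$.

Write $W=\bigcup X_{s_i}$, with finitely many sections $s_i$ of the same degree. Over the affine scheme $U\cap X_{s_i}$ both $Q$ and $H$ are vector bundles, so $f_\alpha$ vanishes there because $j\geq1$. Consequently $s_i^lf_\alpha|_U=0$ for large $l$.

The cut-off maps $s_i^lf_\alpha$ are the components of a map
$$f:Q\longrightarrow H^{\oplus m}(N')[j].$$
It is zero over $U$, and it is injective on $H^{-j}(Q_x)$ for all $x\in W$. Take $Q_1=\operatorname{fib}(f)$. The assertion about amplitude follows from the long exact sequence. *q.e.d.*

**8.2 Lemma.** *Under the same hypotheses there is $Q_2\in\mathcal T(X)$ of amplitude $[1-j,\max(b,2-j)]$, with $\chi(Q_2)=\chi(Q)$ and $t\in\operatorname{Bun}(Q_2)$.*

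*Proof.* By Lemma 6.1, the projection $Q_1|_U\to H^{\oplus m}[j-1]|_U$ extends to a map $g:Q_1\to H^{\oplus m}(N)[j-1]$. Put $Q_2=\operatorname{fib}(g)$. Then $Q_2|_U\cong Q|_U$. Over $W$, the complex $Q_2$ is an extension of $Q_1$ by a vector bundle placed in degree $2-j$. *q.e.d.*

**8.3 Proposition.** *Let $Q\in\mathcal T(X)$ have weight at least $\dim X$, and let $t\in\operatorname{Bun}(Q)$. There is $Q'\in\mathcal T(X)$ of the same weight with*
$$\operatorname{Bun}(Q')\supset W\cup\{t\}.$$

*Proof.* The complex $P^\vee$ is also positive, so the two lemmas apply to the duals. Apply Lemma 8.2 repeatedly to $Q^\vee$ and $H^\vee$ until the lower end of the amplitude is zero, and dualize. We may thus assume that $Q$ has amplitude $[-j,0]$. Applying Lemma 8.2 as long as $j\ge2$, we reach amplitude $[-1,0]$.

Lemma 8.1 now gives a complex $Q_1$ which is a vector bundle over $W$ and is isomorphic to $Q\oplus H^{\oplus m}$ near $t$. Choose $N$ and a finite dimensional space
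$$\mathbb V\subset\operatorname{Hom}\bigl(Q_1,H^{\oplus m}(N)\bigr)$$
generating $\mathscr H(Q_1,H^{\oplus m})\otimes L^N$. We claim that $Q'=\operatorname{fib}(g)$ works for general $g\in\mathbb V$. It has the required weight.

*At the point $t$.* Some element of $\mathbb V$ induces the projection $(Q_1)_t\to H_t^{\oplus m}$. Hence a general $g$ restricts to a quasi-isomorphism on the summand $H_t^{\oplus m}$. For such $g$ we have $Q'_t\simeq Q_t$, so $t\in\operatorname{Bun}(Q')$.

*Over $W$.* For $x\in W$, Lemma 3.1 gives a surjection
$$\mathbb V\longrightarrow\operatorname{Hom}_{G_x}\bigl((Q_1)_x,H_x^{\oplus m}\bigr)=\prod_\rho\operatorname{Hom}(k^{a_\rho+c_\rho},k^{a_\rho}).$$
Here $\rho$ runs through the constituents of $H_x^{\oplus m}$, with multiplicities $a_\rho$, and $c_\rho$ is the coefficient of $\rho$ in $\chi_x(Q)$. By assumption $c_\rho\ge\dim X$. In the factor indexed by $\rho$, the nonsurjective matrices have codimension $c_\rho+1>\dim X$.

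By Note 1.1, the pairs $(x,g)$ for which $g_x$ is not surjective form a closed subset of $W\times\mathbb V$. The estimate shows that its dimension is less than $\dim\mathbb V$. So a general $g$ is surjective over all of $W$, and $Q'|_W=\ker(g|_W)$ is a vector bundle. *q.e.d.*

## §9. The Presentation Theorem

**9.1 Theorem (Main Theorem).** *Let $X$ be quasi-projective, and let $P$ be any positive perfect complex on $\mathcal X$. There are a vector bundle $E$ and an integer $N>0$ such that $[E_x]=N\chi_x(P)$ at every point $x$.*

*Proof.* Suppose first that $P$ has models Zariski locally. Since $X$ is noetherian, there is an object $H\in\mathcal T(X)$ of positive weight for which $\operatorname{Bun}(H)$ is maximal.

Suppose a point $t$ lies outside $\operatorname{Bun}(H)$. Take a direct sum of $\dim X+1$ copies of the complex in Proposition 7.3. Proposition 8.3 then contradicts maximality. Hence $H$ is a vector bundle.

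In general, let $X'\to X$ be the cover of Proposition 4.3, of degree $n$. The first case gives a vector bundle $E'$ on $\mathcal X_{X'}$, of weight $N'$ say. Its direct image $E$ on $\mathcal X$ is a vector bundle. The representation $E_x$ has a filtration with $n$ quotients, each a fibre of $E'$ at a point over $x$. Thus $[E_x]=nN'\chi_x(P)$. *q.e.d.*

*Proof of Theorem A.* If $P$ is faithful, so is the bundle in Theorem 9.1. Proposition 5.1 then gives (1)$\Rightarrow$(3) and the last assertion. The implication (3)$\Rightarrow$(2) is clear. Under (2), the bundle associated with the standard representation of $GL_n$ is faithful and positive. *q.e.d.*

# Chapter III. Moduli of Semistable Objects

The central charge supplies the positive complex required by Theorem A. After explaining this, we turn to projectivity.

## §10. The Positive Complex of a Stability Condition

Let $S$ be smooth and projective, and let $\mathcal D\subset D^b(S)$ be admissible. Let $\sigma=(Z,\mathcal P)$ be a stability condition satisfying the support property with respect to a lattice quotient $\Lambda$ of the numerical Grothendieck group.

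The *mass* $m(F)$ is the sum of $|Z|$ over the Harder–Narasimhan factors of $F$. By the support property, objects of bounded mass have only finitely many classes in $\Lambda$.

We say that $\sigma$ *has moduli* if the following holds for every class and phase. The semistable objects form an open substack of finite type in the stack of complexes [Li]. This substack has a proper good moduli space, whose points correspond to the polystable objects. The last condition follows from the usual openness and boundedness hypotheses [AHH; B+, Theorem 21.24]. These stacks have affine diagonal.

We say that $\sigma$ has a *mass-Hom bound* if for each $E$ there is $c_E$ such that
$$\dim\operatorname{Hom}(E,F)\le c_E\,m(F)\qquad\text{for all }F.$$
Serre duality in $\mathcal D$ then gives such a bound for $\operatorname{Hom}(F,E)$ too.

Fix a moduli space $\mathcal M\to M$, of class $v$. Rotate $\sigma$ so that the phase is one, and write $Z=-d+\sqrt{-1}\,r$. Let $\Delta\subset\Lambda$ be the finite set of classes of stable factors of objects in $\mathcal M$. On $\Delta$ we have $r=0$ and $d>0$.

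Let $\mathcal E$ be the universal family on $S\times\mathcal M$. Each $F\in\mathcal D$ gives a perfect complex
$$P_F=R\mathrm{pr}_{\mathcal M*}(\mathrm{pr}_S^*F^\vee\otimes\mathcal E).$$
At the point $x=\bigoplus E_i\otimes V_i$, where the $E_i$ are distinct stable objects, base change gives
$$G_x=\prod GL(V_i),\qquad(P_F)_x=\bigoplus R\operatorname{Hom}(F,E_i)\otimes V_i.\tag{10.1}$$

*Proof of Theorem B(1).* Approximate $d$ by a rational linear form which is still positive on $\Delta$. The Euler pairing on the numerical Grothendieck group is nondegenerate, so a positive multiple of this form equals $\chi(F,-)$ for some $F\in\mathcal D$.

By (10.1), the constituents of the cohomology of $(P_F)_x$ are exactly the $V_i$, with coefficients $\chi(F,E_i)>0$. So $P_F$ is positive and faithful, and Theorem A applies. Conversely, the good moduli space of a projective GIT quotient is projective. *q.e.d.*

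We recall the Bayer–Macrì class. Write $r=\sum c_a\chi(F_a,-)$ with $c_a\in\mathbb R$, where each $\chi(F_a,-)$ vanishes on $\Delta$. By (10.1), the groups $G_x$ act trivially on $\det P_{F_a}$. This line bundle therefore descends to a line bundle $\ell_a$ on $M$ [Al, Theorem 10.3]. Put $\ell=\sum c_a\ell_a$.

## §11. Families over a Curve

Let $\mathcal F$ be a family in $\mathcal M$ over a smooth connected projective curve $C$. Put
$$\Phi(\xi)=R\mathrm{pr}_{S*}(\mathcal F\otimes\mathrm{pr}_C^*\xi)\in\mathcal D.$$
The complexes $P_{F_a}$ have rank zero. Riemann–Roch therefore gives, for every line bundle $\xi$,
$$\delta:=\deg_C\ell=r(\Phi(\xi)).$$
Call the family *moving* if its general member is stable and $C\to M$ is nonconstant. Let $\mathcal A=\mathcal P((0,1])$. Stable objects of phase one are simple in $\mathcal A$.

The first assertion of the next lemma is the nefness proved in [BM].

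**11.1 Lemma.** *We have $\delta\ge0$. If the family is moving, then for every line bundle $\xi$:*

1. *$\Phi(\xi)\in\mathcal A$;*
2. *a nonzero map $A\to\Phi(\xi)$ with $A\in\mathcal A$ does not factor through $\Phi(\xi(-p))$ for general $p$;*
3. *a nonzero map $\Phi(\xi)\to A'$ with $A'\in\mathcal P((0,1))$ does not extend to $\Phi(\xi(p))$ for general $p$.*

*Proof.* Suppose $A$ has phases $>0$ and $A'$ has phases $<1$. Adjunction and Serre duality on $C$ give perfect complexes $K,K'$ on $C$ such that
$$\operatorname{Hom}(A,\Phi(\xi))=H^0(C,K\otimes\xi),\qquad\operatorname{Hom}(\Phi(\xi),A')=H^0(C,K'\otimes\xi^{-1}).$$
Their fibres at $p$ are $R\operatorname{Hom}(A,\mathcal F_p)$ and $R\operatorname{Hom}(\mathcal F_p,A'[1])$, which have no negative cohomology. Hence $\mathcal H^0(K)$ and $\mathcal H^0(K')$ are torsion free, and they can replace $K$ and $K'$ in these formulas. A nonzero section of a torsion-free sheaf does not vanish at a general point. This proves (2) and (3).

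It also shows that either Hom space is zero when $H^0$ of the general fibre is zero. Taking $A$ of phase $>1$ and $A'$ of phase $<0$ gives $\Phi(\xi)\in\mathcal P([0,1])$, so $\delta\ge0$. For a moving family we can also take $A'$ stable of phase zero, since $\mathcal F_p\not\cong A'[1]$ for general $p$. This proves (1). *q.e.d.*

**11.2 Proposition.** *There is a constant $\kappa$, depending only on $\sigma$ and $v$, such that every moving family admits a line bundle $\xi$ with $m(\Phi(\xi))\le\kappa\delta$.*

*Proof.* Each $F\in\mathcal A$ has a functorial exact sequence $0\to F^+\to F\to F^-\to0$, with phases in $[\frac12,1]$ and in $(0,\frac12)$ respectively. Quotients of $F^+$ have $d\ge0$. A nonzero subobject $T\subset F^-$ satisfies
$$d(T)<0,\qquad r(T)>0,\qquad m(T)\le r(T)-d(T).$$
Put $n(F)=-d(F^-)$ and $e=d(v)>0$.

*First we add points until $F=\Phi(\xi)$ has $F^-=0$.* Suppose $F^-\neq0$. Let $F_1=\Phi(\xi(p))$ for general $p$, and consider the induced map $\alpha:F^-\to F_1^-$. Its cokernel is a quotient of $\mathcal F_p$, and
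$$n(F_1)=n(F)+d(\ker\alpha)-d(\operatorname{coker}\alpha).$$
By Lemma 11.1(3), $\alpha$ is not an isomorphism, so $n(F_1)<n(F)$. The objects $F^-$ met in this process have bounded mass, hence finitely many classes. The process therefore terminates.

*Next we subtract points until $F^+=0$.* Let $r_0>0$ be the least of $1$ and the positive values of $r$ on objects of mass at most $e+1$. Suppose $F^+\ne0$, and let $F_2=\Phi(\xi(-p))$ for general $p$. By Lemma 11.1(2), $F^+$ surjects onto the simple object $\mathcal F_p$. We obtain exact sequences
$$0\to T\to F_2^-\to F^-\to0,\qquad0\to T\to F^+/F_2^+\to\mathcal F_p\to0,$$
where $T=(F^+\cap F_2)/F_2^+$.

The second sequence gives $-d(T)\le e$. Thus either $T=0$ or $r(T)\ge r_0$, and in both cases $-d(T)\le(e/r_0)\,r(T)$. By the first sequence, the inequality
$$n(F)\le(e/r_0)\,r(F^-)$$
is preserved at each step. It holds initially, so $n(F)\le e\delta/r_0$ throughout.

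Each step lowers $d(F)$ by $e$, while $d(F)\ge-n(F)$. The process must therefore reach $F^+=0$. At that stage $m(F)\le\delta+n(F)\le(1+e/r_0)\delta$. *q.e.d.*

**11.3 Corollary.** *Assume a mass-Hom bound, and let $E$ be a stable object in $\mathcal M$. There is $c>0$ with the following property. If a moving family restricts to $E\boxtimes\mathcal O_D$ on an effective divisor $D\subset C$, then $\deg D\le c\,\delta$.*

*Proof.* Take $\xi$ from Proposition 11.2. By Lemma 11.1(1), the sequence
$$0\to\Phi(\xi(-D))\to\Phi(\xi)\to E^{\oplus\deg D}\to0$$
is exact in $\mathcal A$. So $\deg D\le\dim\operatorname{Hom}(\Phi(\xi),E)$, and the mass-Hom bound applies. *q.e.d.*

## §12. Projectivity

We use two known results.

- **Semistable reduction** [AHH, Theorem A.8]. Suppose a map from a smooth curve to a good moduli space lifts to the stack over a dense open set. After a finite cover of the curve, the lift extends everywhere.
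- **The Nakai–Moishezon criterion** [FM]. A real line bundle on a proper algebraic space is ample if its top self-intersection on every integral closed subspace of positive dimension is positive. In particular the space is then a projective scheme.

*Proof of Theorem B(2).* Semistable reduction and Lemma 11.1 show that $\ell$ is nef. Let $\Gamma\subset M$ be integral and closed, of dimension $n>0$. We must show that $\ell^n\cdot\Gamma>0$.

There are finitely many decompositions $v=\sum v_i$ with $v_i\in\Delta$. The direct sum maps from the corresponding products of stacks of stable objects jointly cover $M$. The image of one of them contains the generic point of $\Gamma$. Take a generically finite multisection over $\Gamma$ in an atlas, compactify it, and resolve singularities. This gives:

- a smooth projective variety $B$ and a generically finite surjection $\beta:B\to\Gamma$;
- a dense open $B^\circ$ on which $\beta$ is quasi-finite;
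- families $\mathcal F_i$ of stable objects of phase one over $B^\circ$, whose sum induces $\beta$.

Fix a point $b\in B^\circ$, and let $C_0\subset B$ be an integral curve through $b$. By properness of the moduli spaces and semistable reduction, there is a finite map $C\to C_0$ from a smooth curve over which all $\mathcal F_i$ extend to semistable families. Let $a$ be its degree, and let $\delta_i\ge0$ be the degrees attached to these families in §11. Then
$$a\,(\beta^*\ell\cdot C_0)=\sum_i\delta_i.$$

Since $\beta$ does not contract $C_0$, at least one of the families is moving. Each family is constant on the scheme-theoretic inverse image of $b$, which is a divisor of degree $a\operatorname{mult}_bC_0$. Apply Corollary 11.3 to the finitely many stable objects $(\mathcal F_i)_b$. We obtain $\varepsilon>0$, independent of $C_0$, such that
$$\beta^*\ell\cdot C_0\ge\varepsilon\operatorname{mult}_bC_0.$$

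On the blow-up of $B$ at $b$, the pullback of $\ell$ minus $\varepsilon$ times the exceptional divisor is therefore nef. Its top self-intersection is nonnegative, so $(\beta^*\ell)^n\ge\varepsilon^n>0$.

Hence $\ell$ is ample and $M$ is projective. By Theorem B(1), $\mathcal M$ is a projective GIT quotient. *q.e.d.*

## Bibliography

[Al] J. Alper, *Good moduli spaces for Artin stacks*, Ann. Inst. Fourier 63 (2013).

[AHH] J. Alper, D. Halpern-Leistner, J. Heinloth, *Existence of moduli spaces for algebraic stacks*, Invent. Math. 234 (2023).

[AHR1] J. Alper, J. Hall, D. Rydh, *A Luna étale slice theorem for algebraic stacks*, Ann. of Math. 191 (2020).

[AHR2] J. Alper, J. Hall, D. Rydh, *The étale local structure of algebraic stacks*, arXiv:1912.06162.

[ABCH] D. Arcara, A. Bertram, I. Coskun, J. Huizenga, *The minimal model program for the Hilbert scheme of points on $\mathbb P^2$ and Bridgeland stability*, Adv. Math. 235 (2013).

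[B+] A. Bayer, M. Lahoz, E. Macrì, H. Nuer, A. Perry, P. Stellari, *Stability conditions in families*, Publ. Math. IHÉS 133 (2021).

[BM] A. Bayer, E. Macrì, *Projectivity and birational geometry of Bridgeland moduli spaces*, J. Amer. Math. Soc. 27 (2014).

[Br] T. Bridgeland, *Stability conditions on triangulated categories*, Ann. of Math. 166 (2007).

[dJ] A. J. de Jong, *A result of Gabber*, preprint.

[EHKV] D. Edidin, B. Hassett, A. Kresch, A. Vistoli, *Brauer groups and quotient stacks*, Amer. J. Math. 123 (2001).

[Fa] G. Faltings, *Stable $G$-bundles and projective connections*, J. Algebraic Geom. 2 (1993).

[FM] O. Fujino, K. Miyamoto, *Nakai–Moishezon ampleness criterion for real line bundles*, Math. Ann. 385 (2023).

[HR] J. Hall, D. Rydh, *Perfect complexes on algebraic stacks*, Compos. Math. 153 (2017).

[HLR] D. Halpern-Leistner, A. Robotis, *The space of augmented stability conditions*, arXiv:2501.00710.

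[Kr] A. Kresch, *On the geometry of Deligne–Mumford stacks*, Proc. Sympos. Pure Math. 80 (2009).

[KV] A. Kresch, A. Vistoli, *On coverings of Deligne–Mumford stacks and surjectivity of the Brauer map*, Bull. London Math. Soc. 36 (2004).

[Li] M. Lieblich, *Moduli of complexes on a proper morphism*, J. Algebraic Geom. 15 (2006).

[LO] W. Lück, B. Oliver, *The completion theorem in $K$-theory for proper actions of a discrete group*, Topology 40 (2001).

[MYY] H. Minamide, S. Yanagida, K. Yoshioka, *Some moduli spaces of Bridgeland's stability conditions*, Int. Math. Res. Not. (2014).

[Ne] A. Neeman, *The Grothendieck duality theorem via Bousfield's techniques and Brown representability*, J. Amer. Math. Soc. 9 (1996).

[Pa] J. Pardon, *Enough vector bundles on orbispaces*, Compos. Math. 158 (2022).

[SGA3] M. Demazure, A. Grothendieck, *Schémas en groupes II*, Lecture Notes in Math. 152 (1970).

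[Ta] T. Tajakka, *Uhlenbeck compactification as a Bridgeland moduli space*, Int. Math. Res. Not. (2023).

[Th1] R. W. Thomason, *Equivariant resolution, linearization, and Hilbert's fourteenth problem over arbitrary base schemes*, Adv. Math. 65 (1987).

[Th2] R. W. Thomason, *The classification of triangulated subcategories*, Compos. Math. 105 (1997).

[TT] R. W. Thomason, T. Trobaugh, *Higher algebraic $K$-theory of schemes and of derived categories*, The Grothendieck Festschrift III (1990).

[Tr] G. Trentinaglia, *Tannaka duality for proper Lie groupoids*, PhD thesis, Utrecht University (2008), arXiv:0809.3394.
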